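\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\ee}{\mathbf e}
\newcommand{\avg}{\operatorname*{avg}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\diam}{diam}

\title{Integrality and regularity of anisotropic phase interfaces}
\author{Claude}
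\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the energy of every bounded-energy sequence of critical points of the anisotropic Allen--Cahn functional on a closed $n$-manifold concentrates on a stationary integral varifold, as conjectured by De Rosa and Pigati. No stability is assumed, and the double-well potential is general. Under a Morse index bound, we show that the limit is a smooth embedded hypersurface away from a closed set of dimension at most $n-3$. Finally, we construct min-max critical points whose limit interface is smooth if $n=3$, and has a singular set of dimension strictly less than $n-3$ if $n\ge4$.
\end{abstract}

\section{Introduction}

The Allen--Cahn equation gives a diffuse approximation of minimal hypersurfaces. Hutchinson and Tonegawa \cite{HT} showed that solutions with bounded energy concentrate on a stationary integral varifold. For stable solutions, Tonegawa and Wickramasekera \cite{TW} deduced the regularity of the limit from the theory in \cite{Wic}, and Guaraco \cite{Gua} turned these facts into a min-max construction. These arguments rest on the monotonicity formula, which is unavailable for anisotropic energies \cite{All74}.

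Let $(M^n,g)$ be a closed connected Riemannian manifold, $n\ge2$. Let $F:TM\to[0,\infty)$ be even and $1$-homogeneous on the fibers, smooth and positive off the zero section, and uniformly convex in non-radial directions. Let $W\in C^\infty([-1,1])$ satisfy
\begin{equation}\label{W}
W>0\ \text{ on }(-1,1),\qquad W(\pm1)=W'(\pm1)=0<W''(\pm1).
\end{equation}
We study critical points $u:M\to[-1,1]$ of
\[
E_\e(u):=\int_M e_\e(u),\qquad e_\e(u):=\frac\e2F(x,\nabla u)^2+\frac{W(u)}\e .
\]
We set $f:=\sqrt{2W}$ and $c_W:=\int_{-1}^1f$, and attach to $u$ the $(n-1)$-varifold
\[
V_u(\psi):=c_W^{-1}\int_{\{\nabla u\ne0\}}\psi\bigl(x,(\nabla u)^\perp\bigr)f(u)|\nabla u| .
\]

De Rosa and Pigati \cite{DRP} assumed in addition that $\sqrt W$ is uniformly concave. They proved a Modica-type bound and showed that the energy concentrates on an integral $F$-stationary varifold, provided the solutions are limits of critical points of smoothed functionals with bounded Morse index. Applied to mountain-pass solutions, this produces a nontrivial integral $F$-stationary varifold. They conjectured that the index bound is unnecessary \cite[Remark 1.3]{DRP}, and left the regularity of the limit open. Our first result proves the conjecture.

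\begin{theorem}\label{A}
Let $u_k$ be critical points of $E_{\e_k}$, with $\e_k\to0$ and $\sup_kE_{\e_k}(u_k)<\infty$. Along a subsequence, $V_{u_k}$ converges to an integral $F$-stationary varifold $V$, and
\[
e_{\e_k}(u_k)\,d\mathrm{vol}_g\rightharpoonup c_WF(x,\nu_x)\,d\|V\|,\qquad
\int_M\Bigl|\frac{W(u_k)}{\e_k}-\frac{\e_k}2F(x,\nabla u_k)^2\Bigr|\to0,
\]
where $\nu_x$ is the unit normal of $V$. Moreover, $|u_k|\to1$ locally uniformly off $\Sigma:=\spt\|V\|$, and $\|V\|(B_r(x))\ge cr^{n-1}$ for $x\in\Sigma$ and $r\le c$, where $c=c(M,g,F,W)>0$.
\end{theorem}

Let $\Sing V$ be the closed set of points of $\Sigma$ near which $V$ is not a multiple of a smooth embedded hypersurface. Our regularity theorem requires the following consequence of having Morse index at most $m$ (see Section~\ref{sec:AC}):
\begin{equation}\label{Im}
\text{among any $m+1$ disjoint open sets, there is one in which $u_k$ is stable.}\tag{$I_m$}
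\end{equation}

\begin{theorem}\label{B}
In Theorem~\ref{A}, suppose that every $u_k$ satisfies \eqref{Im}.
\begin{itemize}
\item[(i)] If $n\le3$, then $\Sing V$ has at most $m$ points. If $n\ge4$, then $\dim_\HH\Sing V\le n-3$.
\item[(ii)] Suppose also that $\|V\|(B_r(x))\le\Lambda r^{n-1}$ for all $x$ and $r$. If $n=3$, then $\Sing V=\emptyset$. If $n\ge4$, then $\dim_\HH\Sing V\le n-3-\alpha$, for some $\alpha=\alpha(M,g,F,W,\Lambda)>0$.
\end{itemize}
\end{theorem}

Part (i) applies to the solutions constructed in \cite{DRP}. A min-max over monotone paths also gives the density bound in (ii), and hence the following strengthening of \cite[Theorem 1.2]{DRP}.

\begin{theorem}\label{C}
Let $n\ge3$. There are min-max critical points $u_\e$ of $E_\e$ such that, along a subsequence of any $\e_k\to0$, the limit $V$ in Theorem~\ref{A} is a nonempty smooth embedded $F$-minimal hypersurface with integer multiplicities, up to a closed singular set. This set is empty if $n=3$, and has Hausdorff dimension strictly less than $n-3$ if $n\ge4$.
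\end{theorem}

\begin{remark}
The existence of an $F$-minimal hypersurface with $\HH^{n-3}$-negligible singular set is due to De Philippis, De Rosa and Li \cite{DDL}, who used Almgren--Pitts theory and built on \cite{DD}. The new point in Theorem~\ref{C} is that such a hypersurface arises as an Allen--Cahn limit. The regularity matches that of minimizers \cite{ASS}, which can be singular already for $n=4$ \cite{Mor}. We do not know whether the density bound in Theorem~\ref{B}(ii) can be dropped, and we do not claim that our min-max value equals the unconstrained mountain-pass value. The multiplicity of limits which are assumed to be smooth and strictly stable is studied in \cite{CL}.
\end{remark}

Let us describe the proofs. The main step in Theorem~\ref{A} is the lower density bound. For rectifiable varifolds, such bounds follow from the recent anisotropic Michael--Simon inequalities \cite{FT,DGPR}; we do not use them, and argue directly on the PDE. We first prove a multiplicative form of Modica's inequality \cite{Mod},
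\[
\e F(x,\nabla u)\le(1+C\e)\sqrt{2W(u)}.
\]
Unlike the additive bound of \cite{DRP}, it remains informative where $|u|$ is exponentially close to $1$. It implies that a diffuse distance from the interface, of the kind used in \cite{Ilm,Wan}, is a supersolution up to an error controlled by the energy. Small energy near an interface point would then contradict the strong maximum principle. The rest follows the plan of \cite{DRP}, based on the stress-energy tensor, the atomic condition \cite{DDG} and Allard's constancy lemma.

Theorem~\ref{B} rests on a sheeting theorem. The known ones for stable hypersurfaces \cite{SS,All83,Bel} assume that the singular set is small, and \cite{Wic} concerns the area functional. We use instead that the level sets of $u_k$ are ordered and, as in \cite{Ton}, have curvature bounded in $L^2$. Numbering the layers by the vertical variation of $u_k$, we show that the \emph{ordered} sheets of $V$ have Sobolev gradients. Together with a version of Schoen's tilt inequality \cite{SS}, this makes each sheet harmonic after blow-up. Either the tilt decays or the sheets separate, and we conclude by induction on their number.

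The min-max argument adapts the nested sweepouts of \cite{ChL,CLS}. The idea that they yield upper density bounds comes from \cite{DDL}.

\section{Preliminaries}

\subsection{Terminology}
We refer to \cite{Sim} for varifolds, and set $d:=n-1$. In $\R^n$ we write $x=(y,t)\in\R^d\times\R$ and $\nu=(\nu',\nu_n)$. Greek indices range from $1$ to $d$, $B^d_r$ is a ball in $\R^d$, and $\omega_d:=|B_1^d|$. We view varifolds as measures in $(x,\nu)$ which are even in the unit normal $\nu$. For an integral varifold, $\theta$ is the multiplicity and $\Sigma$ the support.

\subsection{Anisotropic energies}
We work in charts in which $d\mathrm{vol}_g=dx$, and regard $F=F(x,p)$ as a function of covectors. Then $G:=F^2/2$ has $G_{pp}$ bounded and uniformly positive definite for $p\neq0$, and $G_p=G_{pp}p$. The first variation of $\int F\,dV$ is
\begin{equation}\label{fv}
\delta_FV(X)=\int\bigl[F_x\cdot X+F\dv X-\nu_iF_{p_j}\de_jX_i\bigr](x,\nu)\,dV .
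\end{equation}
For $\delta\in(0,1]$, we call $F$ a \emph{$(\Lambda,\delta)$-integrand} if $G_{pp}\ge\Lambda^{-1}I$ and, on $\{|p|=1\}$, the derivatives of $G$ of order at most $3$ are bounded by $\Lambda$, and those involving $x$ by $\Lambda\delta$. We use the following two results.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3]{DDG}}]\label{ddg}
Let $F$ be as above and let $V$ be a $d$-varifold such that $\delta_FV$ is a Radon measure. If $\liminf_{r\to0}r^{-d}\|V\|(B_r(x))>0$ for $\|V\|$-a.e.\ $x$, then $V$ is rectifiable.
\end{theorem}

\begin{lemma}[{\cite[1.(4)]{All86}}]\label{const}
Let $m_k\ge0$ converge weakly, as measures on a ball, to a constant $m$. If $Dm_k=\dv X_k+Y_k$ with $X_k,Y_k\to0$ in $L^1$, then $m_k\to m$ in $L^1_{loc}$.
\end{lemma}

\subsection{Anisotropic Allen--Cahn}\label{sec:AC}
In a chart, a critical point is a weak solution of
\begin{equation}\label{eq}
\dv G_p(x,Du)=\e^{-2}W'(u).
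\end{equation}
The bound $|u|\le1$ is automatic under the assumptions of \cite{DRP}. Solutions belong to $W^{2,2}_{loc}\cap C^{1,\beta}_{loc}$ for some $\beta>0$, with uniform $C^{1,\beta}$ estimates at scale $\e$, and they are smooth where $Du\ne0$ \cite{LU,Tol}. In particular $|Du|\le C/\e$. By the Harnack inequality for $1\mp u$, we have $|u|<1$ unless $u\equiv\pm1$; we discard these two solutions.

Under a change of variables $x=x_0+rL\tilde x$, with $r\le1$ and $L$ linear, we get a solution with parameter $\e/r$ for a $(C_L\Lambda,r\delta)$-integrand, and $V_u$ transforms by push-forward.

Let $\Phi(s):=c_W^{-1}\int_0^sf$, and let $\xi_\e(u):=W(u)/\e-\e F(x,Du)^2/2$ be the discrepancy. We have
\begin{equation}\label{equi}
e_\e-\e F(x,Du)^2=\frac{f(u)^2}\e-e_\e=\xi_\e,\qquad 0\le e_\e-f(u)F(x,Du)\le|\xi_\e| .
\end{equation}
Along a sequence we write $e_k$, $\xi_k$, $V_k$ and $\nu_k:=Du_k/|Du_k|$.

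We say that $u$ is \emph{stable} in an open set $U$ if
\[
\mathcal Q_u(\varphi):=\int_{\{Du\ne0\}}\Bigl[\e\,G_{pp}(x,Du)[D\varphi,D\varphi]+\frac{W''(u)}\e\varphi^2\Bigr]\ge0
\]
for all $\varphi\in H^1_0(U)$ vanishing a.e.\ on $\{Du=0\}$. This restriction makes the lack of smoothness of $G$ at $p=0$ irrelevant. For such $\varphi$, dominated convergence shows that $\mathcal Q_u(\varphi)$ is the limit of the second variations of the smoothed functionals of \cite{DRP}, along any sequence converging to $u$ in $C^1$. Hence the limits of critical points of index at most $m$ considered there satisfy \eqref{Im}.

\section{Min-max over monotone paths}

In this section $n\ge3$ and $\e$ is small, and we write $E=E_\e$. We extend $W$ to a $C^2$ function on $\R$, quadratic outside $[-1,1]$. Let $\mathcal X:=H^1(M;[-1,1])$ and $\mathsf T(s):=\max\{-1,\min\{s,1\}\}$. Composition with $\mathsf T$ does not increase $E$, and
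\begin{equation}\label{lattice}
E(v\wedge w)+E(v\vee w)=E(v)+E(w).
\end{equation}
A \emph{chain} is a pointwise nondecreasing, $L^2$-continuous path $(\gamma_t)$ in $\mathcal X$, defined on a compact interval. Its \emph{height} is $\sup_tE(\gamma_t)$. Let $c_\e$ be the infimum of the heights of chains from $-1$ to $1$.

We claim that $c\le c_\e\le C$, uniformly in $\e$. If $\phi$ is a Morse function, then $|\{|\phi-t|<\e\}|\le C\e$ since $n\ge3$, so the chain $\mathsf T((t-\phi)/\e)$ has bounded height. Conversely, every chain from $-1$ to $1$ contains some $v$ with $\int\Phi(v)=0$. By the Poincar\'e inequality,
\[
c\le\int_M\bigl(|\Phi(v)|+W(v)\bigr)\le C\int_M|\nabla\Phi(v)|+\e E(v)\le CE(v).
\]

\begin{proposition}\label{minmax}
There is a critical point $u$ with $E(u)=c_\e$ such that every chain from some $a\le u$ to some $b\ge u$ has height at least $c_\e$.
\end{proposition}

\begin{proof}
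Chains from $-1$ to $1$ are uniformly Lipschitz in $L^1$ once they are parametrized by $\int\gamma_t$. By Arzel\`a--Ascoli and lower semicontinuity, one of them has height $c_\e$. We call such chains \emph{optimal}.

Fix $K>\e^{-1}\sup|W''|$. For $v\in\mathcal X$, let $Jv$ be the minimizer of the uniformly convex functional $I_v(w):=E(w)+\frac K2\|w-v\|_{L^2}^2$ on $H^1(M)$. Then $Jv\in\mathcal X$, $J(\pm1)=\pm1$, and $J$ is continuous from $L^2$ to $H^1$. Moreover $E(Jv)\le E(v)$, with equality only if $v=Jv$, in which case $v$ is critical. If $v\le v'$, then \eqref{lattice} gives
\[
I_v(w\wedge w')+I_{v'}(w\vee w')\le I_v(w)+I_{v'}(w'),
\]
so $Jv\le Jv'$ by uniqueness. Thus $J$ maps optimal chains to optimal chains along which $E$ is continuous.

Call a critical point $v$ a \emph{pass} if $E(v)=c_\e$ and $v=\gamma_{t_0}$ for an optimal chain with $E(\gamma_t)<c_\e$ for $t<t_0$. Given any optimal chain, consider the first time $t_0$ at which $E(J\gamma_t)=c_\e$. Then $\gamma_{t_0}=J\gamma_{t_0}$ is a pass. Consequently:
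\begin{equation}\label{advance}
\text{if $\gamma$ is optimal and $E(\gamma_t)<c_\e$ for $t\le s$, there is a pass $v\ge\gamma_s$.}
\end{equation}
Choose passes $u_j$ such that $\int u_j$ tends to the supremum over all passes. A subsequence converges in $C^1$ to a critical point $u$ with $E(u)=c_\e$.

Suppose that a chain from $a\le u$ to $b\ge u$ has height less than $c_\e$. Adding $u_j-u$ and composing with $\mathsf T$, we get, for large $j$, chains $\sigma^j$ from $a_j\le u_j$ to $b_j\ge u_j$ of height at most $c_\e-\eta$, with $\eta>0$ fixed. Let $v_j^-$ minimize $E$ on the order interval $[a_j,u_j]$, and let $v_j^+$ minimize it on $[u_j,b_j]$. Both have energy at most $c_\e-\eta$. By \eqref{lattice} and minimality,
\[
E(w\wedge v_j^-)\le E(w)\ \text{ if }w\le u_j,\qquad E(w\vee v_j^-)\le E(w)\ \text{ if }w\ge a_j,
\]
and symmetrically for $v_j^+$. Let $\gamma$ be the chain associated with the pass $u_j=\gamma_{t_0}$, and concatenate
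\[
(\gamma_t\wedge v_j^-)_{t\le t_0},\qquad \bigl((\sigma^j_t\vee v_j^-)\wedge v_j^+\bigr)_t,\qquad(\gamma_t\vee v_j^+)_{t\ge t_0}.
\]
This is an optimal chain, and its energy is less than $c_\e$ until it reaches $v_j^+$. By \eqref{advance} there is a pass above $v_j^+\ge u_j$. The choice of $u_j$ forces $\int(v_j^+-u_j)\to0$. Hence $v_j^+\to u$ in $L^1$ and $E(u)\le c_\e-\eta$, a contradiction.
\end{proof}

\begin{corollary}\label{minmax2}
This critical point satisfies $(I_1)$, and $\int_{B_r(x)}e_\e(u)\le Cr^d$ for all $x\in M$ and $r\ge\e$, with $C$ independent of $\e$.
\end{corollary}

\begin{proof}
Since $c_\e\le C$, we may assume that $r$ is small. Let $0\le\chi\le1$ equal $1$ on $B_r(x)$ and $0$ off $B_{r+\e}(x)$, with $|\nabla\chi|\le C/\e$. The chain
\[
(1-\chi)u+\chi\,\mathsf T\bigl((t-\operatorname{dist}(\cdot,x))/\e\bigr),\qquad-\e\le t\le r+2\e,
\]
starts below $u$ and ends above $u$. Since $|\nabla u|\le C/\e$, its height is at most $E(u)-\int_{B_r(x)}e_\e(u)+Cr^d$. Proposition~\ref{minmax} gives the energy bound.

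Suppose that $\mathcal Q_u(\varphi_i)<0$ for admissible $\varphi_i\in H^1_0(U_i)$, where $U_1\cap U_2=\emptyset$. Taking absolute values and truncating, we may assume that the $\varphi_i$ are nonnegative and bounded. By dominated convergence, $E(u+s\varphi_i)=E(u)+\frac{s^2}2\mathcal Q_u(\varphi_i)+o(s^2)$, and the two increments add. For small $s>0$, let $(s_1,s_2)$ move linearly from $(-s,-s)$ to $(s,-s)$ and then to $(s,s)$. The chain $u+s_1\varphi_1+s_2\varphi_2$ has height less than $E(u)$, contradicting Proposition~\ref{minmax}.
\end{proof}

\section{A multiplicative Modica bound}

The function $f$ is smooth on $[-1,1]$, with simple zeros at $\pm1$. Following an idea of \cite{HT}, we perturb it before applying the maximum principle. Let $q(s):=\cosh K-\cosh Ks$. For $0\le s<1$ we have $f'/f\le-(1-s)^{-1}+C_W$ and, by concavity, $|q'|/q\le(1-s)^{-1}$. The case $s\le0$ is symmetric. Since $|q'|\le|q''|/K$, we can fix $K=K(W)$ such that
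\begin{equation}\label{q}
q'\Bigl(\frac{q'}q-\frac{f'}f\Bigr)\le C_W|q'|\le\frac{|q''|}2\quad\text{on }(-1,1).
\end{equation}
Note that $q$ and $f$ are comparable. For $\lambda\ge0$ set $h_\lambda:=(f^2+\lambda q^2)^{1/2}$.

\begin{theorem}\label{modica}
There are $C_1,\e_0>0$, depending only on $M,g,F,W$, such that every critical point of $E_\e$ with $\e\le\e_0$ satisfies
\[
\e F(x,\nabla u)\le h_{C_1\e}(u)\le(1+C\e)f(u).
\]
\end{theorem}

\begin{proof}
For any $\lambda\ge0$, write $h=h_\lambda$ and put
\[
z:=\e\int_0^u\frac{ds}{h(s)},\qquad w:=F(x,Dz)^2,\qquad Y:=G_p(x,Dz).
\]
By homogeneity, \eqref{eq} becomes
\begin{equation}\label{eqz}
\e\dv Y=B(u)+h'(u)(1-w),\qquad B:=\frac{W'-hh'}h=-\frac{\lambda qq'}h .
\end{equation}
Since $\max|u|<1$, there is a least $\lambda\ge0$ for which $w\le1$ on $M$. Assume that $\lambda>0$. Then $w=1$ at some point $x_0$, near which $u$ is smooth.

Differentiating $Y$ and $w=2G(x,Dz)$ gives
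\[
(Y\cdot D)Y=\tfrac12G_{pp}Dw+Z(x,Dz),\qquad Z_i:=G_{p_j}G_{p_ix_j}-G_{p_ip_j}G_{x_j}.
\]
We take the divergence at $x_0$, where $Dw=0$, $D^2w\le0$ and $|Dz|$ is comparable to $1$:
\[
\tr\bigl((DY)^2\bigr)+Y\cdot D\dv Y\le C(1+|D^2z|).
\]
As $DY=G_{pp}D^2z+O(1)$, the first term is at least $c|D^2z|^2-C$, and $|\dv Y|\le C(1+|D^2z|)$. At $x_0$ we have $Y\cdot Du=h/\e$, so \eqref{eqz} gives $\dv Y=B/\e$ and $Y\cdot D\dv Y=hB'/\e^2$. Therefore
\begin{equation}\label{bochner}
cB^2+hB'\le C\e^2\quad\text{at }u(x_0).
\end{equation}
A direct computation and \eqref{q} give
\[
hB'=-\frac{\lambda q}{h^2}\Bigl[f^2\Bigl(q''+q'\Bigl(\frac{q'}q-\frac{f'}f\Bigr)\Bigr)+\lambda q^2q''\Bigr]\ge\frac{\lambda q|q''|}2 ,
\]
while $B^2\ge c\lambda^2(q')^2/(1+\lambda)$. Since $q+(q')^2\ge c$ on $[-1,1]$, we deduce from \eqref{bochner} that $\min\{\lambda,\lambda^2\}\le C\e^2$. Hence $\lambda\le C_1\e$ when $\e$ is small.
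\end{proof}

\section{Lower density bounds}

Let $u_k$ be as in Theorem~\ref{A}. Passing to a subsequence, we assume that $e_k\rightharpoonup\mu$. Fix $\gamma_0\in(0,1/4)$ such that $\sgn(s)h_\lambda'(s)\le-c$ for $|s|\ge1-2\gamma_0$ and $\lambda\in[0,1]$. Fix also a smooth, odd, nondecreasing $\chi$ with $\chi=0$ on $[0,1-2\gamma_0]$ and $\chi=1$ on $[1-\gamma_0,1]$.

\begin{lemma}\label{tail}
For $\gamma\le\gamma_0$ and $0\le\varphi\in C^1_c$, we have
\[
\limsup_{k\to\infty}\int_{\{|u_k|>1-\gamma\}}\varphi\,e_k\le C\gamma\int\varphi\,d\mu .
\]
\end{lemma}

\begin{proof}
Testing \eqref{eq} with $\e_k\varphi\chi(u_k)$ gives
\[
\e_k^{-1}\int\varphi\,|\chi W'|(u_k)\le C\int\varphi\,e_k+C\e_k\int|Du_k||D\varphi| ,
\]
and the last term is $O(\sqrt{\e_k})$. On $\{|u_k|>1-\gamma\}$, Theorem~\ref{modica} gives $e_k\le CW(u_k)/\e_k\le C\gamma|W'(u_k)|/\e_k$.
\end{proof}

The proof is local, and applies also to rescalings of the sequence.

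\begin{proposition}\label{lower}
We have $|u_k|\to1$ locally uniformly off $\spt\mu$. Moreover, $\mu(B_r(x))\ge cr^d$ for $x\in\spt\mu$ and $r\le c$, where $c=c(M,g,F,W)>0$.
\end{proposition}

\begin{proof}
For a critical point $u$ of $E_\e$, take $\lambda=C_1\e$ in \eqref{eqz}, so that $w\le1$ and $|B|\le C\e$. Define
\[
\rho:=\e\int_0^u\frac{\chi(s)}{h(s)}\,ds\ge0 .
\]
Then $F(x,D\rho)^2=\chi(u)^2w\le1$ and, as $F$ is even, $G_p(x,D\rho)=\chi(u)Y$. Thus
\[
\e\dv G_p(x,D\rho)=\chi B+\chi h'(1-w)+\chi'hw .
\]
Where $|u|\ge1-\gamma_0$, the right-hand side is at most $C\e-c(1-F(x,D\rho)^2)$. Elsewhere it is bounded and $W(u)\ge c$. We obtain
\begin{equation}\label{super}
\dv G_p(x,D\rho)+\frac c\e\bigl(1-F(x,D\rho)^2\bigr)\le C+C\frac{W(u)}\e .
\end{equation}

Let $\Sigma'$ be the set of subsequential limits of points $x_k$ with $\sup_k|u_k(x_k)|<1$. At such points $\rho_k(x_k)\to0$. As the $\rho_k$ are uniformly Lipschitz, $\liminf_k\rho_k=0$ on $\Sigma'$. We claim that the lower bound holds on $\Sigma'$.

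If not, there are $r_j\to0$ and $x_j\in\Sigma'$ with $\mu(B_{2r_j}(x_j))=o(r_j^d)$; the sequence $(u_k)$ may depend on $j$. We may work in a single chart, with $x_j\to x_0$. Choose $k=k(j)$ such that
\[
\e_k=o(r_j),\qquad\rho_k(x_j)=o(r_j),\qquad\int_{B_{r_j}(x_j)}e_k=o(r_j^d).
\]
A subsequence of $\tilde\rho_j(x):=\rho_k(x_j+r_jx)/r_j$ converges uniformly on $B_1$ to a Lipschitz function $\tilde\rho\ge0$ with $\tilde\rho(0)=0$. Let $F_j,G_j$ be the rescaled integrands and $Y_j:=(G_j)_p(x,D\tilde\rho_j)$. By \eqref{super},
\[
\dv Y_j+\frac{cr_j}{\e_k}\bigl(1-F_j(x,D\tilde\rho_j)^2\bigr)\le m_j,\qquad\|m_j\|_{L^1(B_1)}\to0 .
\]
The second term is nonnegative and $Y_j$ is bounded, so $F_j(x,D\tilde\rho_j)\to1$ in $L^1_{loc}$.

Next, test $\dv Y_j\le m_j$ with $\varphi\,(\tilde\rho-\tilde\rho_j+\|\tilde\rho-\tilde\rho_j\|_\infty)$, where $0\le\varphi\in C^1_c(B_1)$. This gives $\int\varphi\,Y_j\cdot D(\tilde\rho_j-\tilde\rho)\le o(1)$. By the strong monotonicity of $G_p$, it follows that $D\tilde\rho_j\to D\tilde\rho$ in $L^2_{loc}$. Hence
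\[
F(x_0,D\tilde\rho)=1\ \text{ a.e.},\qquad\dv\bigl(G_{pp}(x_0,D\tilde\rho)D\tilde\rho\bigr)\le0 .
\]
Thus $\tilde\rho$ is a nonconstant supersolution of a linear uniformly elliptic equation with an interior minimum. This is impossible, and the claim follows.

In particular $\overline{\Sigma'}\subset\spt\mu$, and the bound extends to $\overline{\Sigma'}$. Off $\overline{\Sigma'}$ we have $|u_k|\to1$ locally uniformly, so $\mu$ vanishes there by Lemma~\ref{tail}.
\end{proof}

\section{Stress-energy tensor and integrality}

The tensor $T_{ij}:=e_\e\delta_{ij}-\e\,\de_iu\,G_{p_j}(x,Du)$ satisfies, by \eqref{eq},
\begin{equation}\label{stress}
\de_jT_{ij}=\e\,G_{x_i}(x,Du).
\end{equation}

\begin{proposition}\label{rect}
We have $\xi_k\to0$ in $L^1$. Along a subsequence, $V_k$ converges to a rectifiable $F$-stationary varifold $V$, and $d\mu=c_WF(x,\nu_x)\,d\|V\|$.
\end{proposition}

\begin{proof}
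We work in a chart. Let $V'_k$ be the varifold with normal $\nu_k$ and weight $c_W^{-1}\e_kF(x,Du_k)|Du_k|\,dx$. Along a subsequence, $V'_k\to V'$ and $\xi_k\rightharpoonup\xi$. Theorem~\ref{modica} gives $\xi_k\ge-C\e_ke_k$, so $\xi\ge0$ and $|\xi_k|\rightharpoonup\xi$. By \eqref{equi}, \eqref{fv} and \eqref{stress},
\begin{equation}\label{limit}
\int\varphi\,d\mu=\int\varphi\,d\xi+c_W\int\varphi F\,dV',\qquad c_W\delta_FV'(X)+\int\dv X\,d\xi=0 .
\end{equation}

Let $K_x:=\{z:z\cdot p\le F(x,p)\text{ for all }p\}$ be the Wulff shape. On $\de K_x$ we have $z=F_p(x,\nu)$ and $z\cdot\nu=F(x,\nu)$, so the divergence theorem gives
\[
\int_{\de K_x}(FI-\nu\otimes F_p)\,d\HH^d=(n-1)|K_x|\,I .
\]
Let $\alpha_x$ be the image, under the Gauss map, of the area measure of $\de K_x$ divided by $(n-1)|K_x|$. Consider the varifold $V'':=c_WV'+\xi\otimes\alpha_x$. By \eqref{limit},
\[
\delta_FV''(X)=\iint F_x\cdot X\,d\alpha_x\,d\xi ,
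\]
which is a Radon measure. The weight of $V''$ is comparable to $\mu$, so $V''$ is rectifiable by Proposition~\ref{lower} and Theorem~\ref{ddg}. Since $\alpha_x$ has no atoms, this forces $\xi=0$. Now \eqref{equi} shows that $V_k\to V'$, and \eqref{limit} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
It remains to show that the multiplicity $\theta$ is an integer at a point $x_0$ where $V$ has an approximate tangent plane, say $\{t=0\}$. By Proposition~\ref{lower}, the rescalings of $\Sigma$ about $x_0$ converge to this plane in the local Hausdorff sense.

A diagonal argument gives rescaled solutions, still called $u_k$, on a neighborhood of the closure of $Z:=B^d_1\times(-1,1)$, with the following properties. We have $\e_k\to0$, and the integrands converge smoothly to $F(x_0,\cdot)$. The varifolds $V_k$ converge to $\{t=0\}$ with multiplicity $\theta$, and $\xi_k\to0$ in $L^1$. Finally, $|u_k|\to1$ uniformly on $\{|t|\ge1/2\}$. By \eqref{equi}, also $\e_k|D_yu_k|^2\to0$ in $L^1(Z)$.

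Take $\zeta\in C^\infty_c((-1,1);[0,1])$ equal to $1$ on $[-1/2,1/2]$, and let $m_k(y):=\int\zeta e_k\,dt$. By \eqref{stress},
\[
\de_\alpha m_k=\de_\beta\int\zeta\e_k\de_\alpha u_k\,G_{p_\beta}\,dt+\int\e_k\bigl(\zeta G_{x_\alpha}-\zeta'\de_\alpha u_k\,G_{p_n}\bigr)\,dt ,
\]
and both integrals tend to $0$ in $L^1(B_1^d)$. Lemma~\ref{const} gives $m_k\to c_W\theta F(x_0,\ee_n)$ in $L^1_{loc}$.

Fix $\gamma\le\gamma_0$. By Lemma~\ref{tail} and Chebyshev's inequality, there are vertical segments $L_k=\{y_k\}\times(-1,1)$ such that, for large $k$,
\[
\int_{L_k}e_k\to c_W\theta F(x_0,\ee_n),\qquad\int_{L_k}\bigl(|\xi_k|+\e_k|D_yu_k|^2\bigr)\to0,\qquad\int_{L_k\cap\{|u_k|>1-\gamma\}}e_k\le C\gamma\theta .
\]
Suppose that $\de_nu_k=0$ at a point of $L_k$ where $|u_k|\le1-\gamma$. By the $C^{1,\beta}$ estimate, $|\xi_k|+\e_k|D_yu_k|^2\ge c(\gamma)/\e_k$ on a subsegment of length $c(\gamma)\e_k$. This is impossible for large $k$.

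Hence $u_k$ maps each component of $L_k\cap\{|u_k|<1-\gamma\}$ monotonically onto $(-1+\gamma,1-\gamma)$. If $N_k$ is the number of components, \eqref{equi} gives
\[
c_W\theta=\int_{L_k\cap\{|u_k|<1-\gamma\}}f(u_k)|\de_nu_k|+O(\gamma\theta)+o(1)=N_k\int_{-1+\gamma}^{1-\gamma}f+O(\gamma\theta)+o(1).
\]
Letting $k\to\infty$ and then $\gamma\to0$, we conclude that $\theta\in\mathbb N$.
\end{proof}

\section{Curvature bounds for limits of stable solutions}

Let $\Pi:=I-\nu\otimes\nu$. Where $Du\ne0$, the level sets of $u$ have second fundamental form $A_u:=\Pi D^2u\,\Pi/|Du|$. The following inequality is of Sternberg--Zumbrun type \cite{SZ}; compare \cite{Ton,DRP}, and \cite{FS} for the use of horizontal derivatives only.

\begin{lemma}\label{stab}
Let $u$ be a stable solution in $U\subset\R^n$ for a $(\Lambda,\delta)$-integrand. Let $L\subset\R^n$ be a subspace, $D^Lu$ the projection of $Du$ on $L$, and $\pi$ the projection on $L\cap\nu^\perp$. For $\varphi\in C^\infty_c(U)$,
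\[
\int_{\{D^Lu\ne0\}}|\pi A_u|^2|Du|^2\varphi^2\le C\int|D^Lu|^2|D\varphi|^2+C\delta\int|Du|^2\bigl(|\varphi||D\varphi|+\varphi^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $a:=G_{pp}(x,Du)$, and let $u_l$ be the derivatives of $u$ along an orthonormal basis of $L$. They satisfy $\dv(aDu_l+G_{px_l})=\e^{-2}W''(u)u_l$. Test this equation with $u_l\varphi^2$, sum over $l$, and subtract $\e^{-1}\mathcal Q_u(v\varphi)\ge0$, where $v:=|D^Lu|$. We get
\[
\int\Bigl(\sum_la[Du_l,Du_l]-a[Dv,Dv]\Bigr)\varphi^2\le\int v^2a[D\varphi,D\varphi]-\sum_l\int G_{px_l}\cdot D(u_l\varphi^2).
\]
Since $G_{px_l}\cdot Du_l=\de_l\bigl(G_{x_l}(x,Du)\bigr)-G_{x_lx_l}$, an integration by parts bounds the last term by the $\delta$-term in the statement.

The bracket on the left vanishes a.e.\ on $\{v=0\}$. At a point where $v\neq0$, choose the basis with first vector $D^Lu/v$. The bracket becomes $\sum_{l\ge2}a[Du_l,Du_l]\ge c|\pi D^2u|^2\ge c|\pi A_u|^2|Du|^2$.
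\end{proof}

\begin{definition}
Let $F$ be a $(\Lambda,\delta)$-integrand on an open set $U\subset\R^n$. An integral $F$-stationary varifold $V$ is a \emph{stable limit} in $U$ if:
\begin{itemize}
\item $\|V\|(B_r(x))\ge\Lambda^{-1}r^d$ whenever $x\in\Sigma$, $r\le1$ and $B_r(x)\subset U$;
\item there are stable solutions $u_k$ in $U$, with $\e_k\to0$ and integrands $F_k\to F$ in $C^3_{loc}(U\times\mathbb S^d)$, such that $V_k\to V$ and $\xi_k\to0$ in $L^1_{loc}$.
\end{itemize}
\end{definition}

Given a matrix $A$ and $\tau\perp\nu$, we define the tangential derivative of a function $\psi(x,\nu)$ by $\de_\tau\psi:=\psi_x\cdot\tau+\psi_\nu\cdot A\tau$. We write $\dv_T$ for the corresponding divergence on $\nu^\perp$.

\begin{proposition}\label{curv}
Let $V$ be a stable limit. Along a subsequence, $A_{u_k}V_k\rightharpoonup AV$, where $A\in L^2_{loc}(V)$ is symmetric, odd in $\nu$, and $A\nu=0$. For every smooth field $Y(x,\nu)\perp\nu$, compactly supported in $x$,
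\begin{equation}\label{hutch}
\int\dv_TY\,dV=0 .
\end{equation}
Moreover,
\begin{equation}\label{minimal}
F_{pp}:A+F_{x_jp_j}=0\quad V\text{-a.e.},
\end{equation}
and, for every unit vector $b$ and every $\varphi\in C_c^\infty(U)$,
\begin{equation}\label{schoen}
\int|A|^2\varphi^2\,dV\le C\int|\nu\wedge b|^2|D\varphi|^2\,dV+C\delta\int\bigl(|\varphi||D\varphi|+\varphi^2\bigr)\,dV .
\end{equation}
\end{proposition}

In particular, $V$ is a curvature varifold in the sense of \cite{Hut}.

\begin{proof}
By Lemma~\ref{stab} with $L=\R^n$ and \eqref{equi}, the functions $\e_k|A_{u_k}|^2|Du_k|^2$ are locally bounded in $L^1$. For continuous $\psi(x,\nu)\ge0$ with compact support, Cauchy--Schwarz and \eqref{equi} give
\begin{equation}\label{CS}
\int\psi|A_{u_k}|\,dV_k\le C\Bigl(\e_k\int_{\{\psi>0\}}|A_{u_k}|^2|Du_k|^2\Bigr)^{1/2}\Bigl(\int\psi^2\,dV+o(1)\Bigr)^{1/2}.
\end{equation}
By duality, the limit $A$ exists and is locally in $L^2(V)$.

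The field $|D\Phi(u_k)|\,Y(x,\nu_k)$ belongs to $W^{1,2}$. As $Y\perp\nu_k$, its divergence equals $|D\Phi(u_k)|\dv_TY$. Integrating and passing to the limit, we get \eqref{hutch}. The choice $Y=FX-(X\cdot\nu)F_p$ yields
\begin{equation}\label{meancurv}
\delta_FV(X)=\int(X\cdot\nu)\bigl(F_{pp}:A+F_{x_jp_j}\bigr)\,dV ,
\end{equation}
which proves \eqref{minimal}.

By continuity in $b$, it suffices to prove \eqref{schoen} when $V(\{\nu=\pm b\})=0$. Apply Lemma~\ref{stab} with $L=b^\perp$, and argue by duality as above, with test functions supported in $\{\nu\ne\pm b\}$, where $\pi$ is continuous. This gives \eqref{schoen} with $\pi A$ in place of $A$. The range of $\pi$ has codimension one in $\nu^\perp$, and $F_{pp}$ is positive definite on $\nu^\perp$. Thus \eqref{minimal} implies $|A|\le C|\pi A|+C\delta$.
\end{proof}

\begin{remark}\label{compact}
Formula \eqref{meancurv} also holds for the area integrand, so $V$ has isotropic mean curvature $|H|\le C|A|$. Consider stable limits with the same $\Lambda$, locally bounded masses, and integrands converging in $C^3_{loc}$. By \eqref{schoen}, Allard's compactness theorem \cite[42.7]{Sim} and a diagonal argument, a subsequence converges to a stable limit. The supports converge too, by the lower density bound.
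\end{remark}

\section{A sheeting theorem}

A \emph{$(\Lambda,T)$-stack} is a stable limit $V$ in $B^d_2\times I$, with constants $\Lambda,\delta$ and mass at most $\Lambda$. Here $I\ni0$ is an open interval of length at most $T$, and we require $\Sigma$ to have distance at least $1$ from $B^d_2\times\de I$. Let $\Sigma_y:=\Sigma\cap(\{y\}\times I)$. The \emph{excess} and the \emph{width} of $V$ are
\[
\EE:=\Bigl(\int|\nu'|^2\,dV+\delta\Bigr)^{1/2},\qquad\ell:=\avg_{B^d_1}\diam\Sigma_y .
\]
The \emph{number of sheets} of $V$ is the integer closest to $\|V\|(B_1^d\times I)/\omega_d$.

\begin{theorem}\label{sheeting}
Given $\Lambda$, $T$ and $\tau\in(0,1]$, there is $\eta>0$ with the following property. Over $B_1^d$, every $(\Lambda,T)$-stack with $\EE\le\eta$ is a finite sum of smooth graphs of slope at most $\tau$, any two of which are equal or disjoint.
\end{theorem}

\subsection{Ordered sheets}
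Where $\nu_n\ne0$, let $P:=-\nu'/\nu_n$ be the slope, and let $\DD_\alpha$ be the derivative along the tangent vector $\ee_\alpha+P_\alpha\ee_n$. We set $|P|:=\infty$ if $\nu_n=0$. With $w_k:=\Phi(u_k)$, define
\[
[\psi]_k(y):=\int_I\psi\,|\de_nw_k|\,dt,\qquad[\psi](y):=\sum_{x\in\Sigma_y}\theta(x)\psi(x,\nu_x).
\]
These are the densities of the projections of $\psi|\nu_n|V_k$ and $\psi|\nu_n|V$ on $\R^d$. By the lower density bound and the area formula, for a.e.\ $y$ the fiber $\Sigma_y$ is finite and consists of points with non-vertical approximate tangent planes.

Let $\psi(x,\nu)$ be smooth, even in $\nu$, and zero near $\{\nu_n=0\}$ and near $\de I$. Evaluate it at $\nu=\nu_k$, and let $s:=\sgn(\de_nw_k)$. Then $\psi s\,Dw_k\in W^{1,2}_{loc}$, and
\begin{equation}\label{curl}
\de_\alpha(\psi s\,\de_nw_k)-\de_n(\psi s\,\de_\alpha w_k)=|\de_nw_k|\,\DD_\alpha\psi .
\end{equation}
By the Leibniz rule, this persists if $\psi$ is multiplied by a bounded $W^{1,2}$ function. Integrating in $t$, and then letting $k\to\infty$, we obtain
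\begin{equation}\label{sum}
\de_\alpha[\psi]_k=[\DD_\alpha\psi]_k,\qquad\de_\alpha[\psi]=[\DD_\alpha\psi].
\end{equation}
In particular $[\psi]_k$ is locally bounded in $W^{1,1}$, so $[\psi]_k\to[\psi]$ in $L^1_{loc}$.

Fix $\sigma:=\zeta(t)\sigma_0(P)$, with smooth factors taking values in $[0,1]$. Here $\zeta\in C_c^\infty(I)$ equals $1$ near $\Sigma$, while $\sigma_0=1$ for $|P|\le1$ and $\sigma_0=0$ for $|P|\ge2$. Given $Q\in\mathbb N$, let $\mathcal G$ be the set of $y$ such that $|P|\le1$ on $\Sigma_y$ and $[\sigma](y)=Q$.

\begin{lemma}\label{ordered}
For every stack and every $Q$, there are $v_i,P_i\in W^{1,1}(B_{3/2}^d)$, $i=1,\dots,Q$, with $|v_i|\le T$ and $|P_i|\le2$, such that
\begin{equation}\label{bad}
\int_O\bigl(|Dv_i|+|DP_i|\bigr)\le C(\Lambda,T)\,\|V\|(O\times I)^{1/2}\quad\text{for all Borel }O\subset B^d_{3/2}.
\end{equation}
For a.e.\ $y\in\mathcal G\cap B^d_{3/2}$, the values $v_1\le\dots\le v_Q$ list $\Sigma_y$ with multiplicity. Moreover, with $P$ and $\DD P$ evaluated at $(y,v_i)$, we have $Dv_i=P_i=P$ and $DP_i=\DD P$, and
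\begin{equation}\label{graph}
F_{p_\alpha p_\beta}\de_\alpha P_{i\beta}=F_{x_jp_j}\quad\text{at }x=(y,v_i),\ p=(-P_i,1).
\end{equation}
\end{lemma}

\begin{proof}
We count the layers lying below a point by
\[
N_k(y,t):=\int_{\inf I}^t\sigma|\de_nw_k| .
\]
By \eqref{curl}, $\de_\alpha N_k=\sigma s\,\de_\alpha w_k+\int_{\inf I}^t|\de_nw_k|\DD_\alpha\sigma$. The first term equals $-P_\alpha\de_nN_k$. Hence
\[
|\DD_\alpha N_k|\le[|\DD_\alpha\sigma|]_k(y)\quad\text{on }\{\sigma>0\}.
\]
Fix $0\le\beta_i\in C^\infty_c(i-1,i)$ with $\int\beta_i=1$. For $\psi=t$ or $\psi=P$, let $g_k:=[\beta_i(N_k)\sigma\psi]_k$. Since $\de_nN_k=\sigma|\de_nw_k|$, a change of variables gives
\[
[\beta_i(N_k)\sigma]_k\le1,\qquad[|\beta_i'(N_k)|\sigma]_k\le\|\beta_i'\|_{L^1}.
\]
Thus $g_k$ is bounded, and \eqref{sum} gives
\[
|Dg_k|\le C[|\DD(\sigma\psi)|]_k+C[|\DD\sigma|]_k\le C\int_{\spt\zeta}\mathbf 1_{\{|P|\le2\}}(1+|A_{u_k}|)|Dw_k|\,dt .
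\]
By \eqref{CS}, a subsequence converges in $L^1(B^d_{3/2})$ to a $BV$ function $g$ with
\[
|Dg|(O)\le C\,V\bigl(\{y\in O,\ |P|\le2\}\bigr)^{1/2},
\]
first for open sets $O$ and then for Borel sets. The right-hand side vanishes if $|O|=0$, by the area formula. Therefore $g\in W^{1,1}$. This defines $v_i$ and $P_i$, and proves \eqref{bad}.

We now use the $L^1$ convergence of $[\sigma\psi]_k$ for a countable dense family of functions $\psi(t,P)$. Along a subsequence, for a.e.\ $y$, the image of $\sigma|\de_nw_k|\,dt$ under $t\mapsto(t,P(\nu_k))$ converges weakly to $\sum_{\Sigma_y}\theta\sigma\,\delta_{(t,P)}$. The atoms have distinct heights and, if $y\in\mathcal G$, integer masses. In that case, the part of the measure on which $i-1<N_k<i$ concentrates at the $i$-th point of $\Sigma_y$. So $v_i$ is the height of this point and $P_i$ is its slope. The graph of $v_i$ over $\mathcal G$ lies in $\Sigma$, whence $Dv_i=P_i$ a.e.\ on $\mathcal G$.

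For $\phi\in C^\infty_c(I)$, the Sobolev functions $[\sigma\phi(t)P]$ and $\sum_i\phi(v_i)P_i$ agree on $\mathcal G$. Their gradients therefore agree a.e.\ on $\mathcal G$. Since $\DD\sigma=0$ at points of $\Sigma$ with $|P|\le1$, \eqref{sum} gives
\[
\sum_i\phi(v_i)\bigl(DP_i-\DD P(y,v_i)\bigr)=0\quad\text{a.e.\ on }\mathcal G .
\]
On $\mathcal G\cap\{v_i=v_j\}$ we have $P_i=P_j$, and so $DP_i=DP_j$ a.e. Letting $\phi$ range over a countable dense set, we conclude that $DP_i=\DD P$. Finally, \eqref{graph} is \eqref{minimal} in graph coordinates.
\end{proof}

\begin{corollary}\label{lip}
If a stack has $|P|\le1$ $V$-a.e.\ over $B_1^d$, then over $B^d_1$ it is a finite sum of smooth graphs, any two of which are equal or disjoint.
\end{corollary}

\begin{proof}
The function $[\sigma]\in W^{1,1}(B_1^d)$ is integer-valued, hence equal to a constant $Q$. Thus $\mathcal G$ has full measure in $B^d_1$. The $v_i$ are Lipschitz, belong to $W^{2,2}$, and solve \eqref{graph}. This is the Euler--Lagrange equation of $\int F((y,v),(-Dv,1))\,dy$, so they are smooth. As they are ordered, the strong maximum principle gives the last assertion.
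\end{proof}

\subsection{Blow-up}
Given a stack, $\vartheta\in(0,1/8)$ and $b\in\R^d$, let $V^{\vartheta,b}$ be the part over $B^d_2$ of the image of $V$ under $(y,t)\mapsto\vartheta^{-1}(y,t-b\cdot y)$. We compute its excess with $\vartheta\delta$ in place of $\delta$.

\begin{lemma}\label{blowup}
There are $C_0\ge1$ and $c_0>0$, depending only on $n$ and $\Lambda$, such that the following holds. Let $V^j$ be $(\Lambda,T)$-stacks with $\EE_j\to0$. Along a subsequence:
\begin{itemize}
\item[(i)] Over $B^d_{3/2}$, the varifolds $V^j$ and their supports converge to a sum of $Q\ge0$ horizontal planes, at heights $\tau_1\le\dots\le\tau_Q$. If $Q\ge1$, then $\ell_j\to\tau_Q-\tau_1$.
\item[(ii)] If $Q\ge1$ and $\vartheta\in(0,1/8)$, there are $b_j$ with $|b_j|\le C_0\EE_j$ such that, for large $j$, the excess and width of $(V^j)^{\vartheta,b_j}$ satisfy
\begin{equation}\label{decay}
\EE_j'\le C_0\bigl(\vartheta^{1/2}\EE_j+\min\{\EE_j,\ell_j\}\bigr),\qquad\ell'_j\ge\frac{c_0}\vartheta\ell_j-\EE_j .
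\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $j$. In Steps 1 and 2 the constants may depend on $T$.

\emph{Step 1: the bad set is small.} By \eqref{schoen} with $b=\ee_n$, we have $\int_{B^d_{7/4}\times I}|A|^2\,dV\le C\EE^2$. Take $\varphi\in C^\infty_c(B^d_{7/4})$ equal to $1$ on $B^d_{3/2}$. Take also an even partition of unity $\chi_1,\dots,\chi_n$ on the sphere, with $\nu_l\ne0$ on $\spt\chi_l$. Let $\psi_l:=\varphi^2\zeta|\nu'|^2\chi_l$.

Formula \eqref{sum} holds equally for the sums of $\theta\psi_l$ along lines parallel to $\ee_l$. These sums have compact support, and the $L^1$ norm of their gradient is at most
\[
C\int_{B^d_{7/4}\times I}\bigl(|\nu'|^2+|\nu'||A|\bigr)\,dV\le C\EE^2 .
\]
We apply the Sobolev embedding into $L^{1+1/d}$. Since $\theta\ge1$, we have $\sum\theta\psi_l^{1+1/d}\le(\sum\theta\psi_l)^{1+1/d}$, and so
\begin{equation}\label{higher}
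\int_{B^d_{3/2}\times I}|\nu'|^{2+2/d}\,dV\le C\EE^{2+2/d}.
\end{equation}
From now on we work over $B^d_{3/2}$. By \eqref{higher}, the set $\{|P|>1\}$ has mass at most $C\EE^{2+2/d}$. Hence
\[
\int|D[\sigma]|\le C\int_{\{|P|>1\}}|A|\,dV\le C\EE^{2+1/d}.
\]
Off the projection of $\{|P|>1\}$, the function $[\sigma]$ is integer-valued. By the Poincar\'e inequality, $\int|[\sigma]-Q|\le C\EE^{2+1/d}$ for an integer $Q\le C(n)\Lambda$, which we may assume independent of $j$. Thus $\mathcal B:=B^d_{3/2}\setminus\mathcal G$ satisfies $|\mathcal B|+\|V\|(\mathcal B\times I)=o(\EE^2)$, and \eqref{bad} gives
\begin{equation}\label{small}
\int_{\mathcal B}\bigl(|Dv_i|+|DP_i|\bigr)=o(\EE).
\end{equation}

\emph{Step 2: harmonic limits.} On $\mathcal G$ we have $|DP_i|\le C|A|$. With \eqref{small}, this shows that $P_i/\EE$ is bounded in $W^{1,1}$ and that $Dv_i-P_i=o(\EE)$ in $L^1$. Let $t_i:=\avg_{B^d_1}v_i$. Along a subsequence, $t_i\to\tau_i$ and
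\[
(v_i-t_i)/\EE\to z_i\ \text{ in }W^{1,1},\qquad\mathbf 1_{\mathcal G}P_i/\EE\to Dz_i\ \text{ in }L^2 ,
\]
where the second convergence uses \eqref{higher}. Since $\diam\Sigma_y=v_Q-v_1$ on $\mathcal G$, we have $\ell=t_Q-t_1+o(\EE)$. These facts and the lower density bound prove (i).

Let $a$ be the limit of the uniformly elliptic matrices $(F_{p_\alpha p_\beta}(0,\ee_n))_{\alpha\beta}$. By \eqref{graph}, \eqref{small} and $\delta\le\EE^2$, we have $a_{\alpha\beta}\de_\alpha P_{i\beta}=o(\EE)$ in $L^1$. Therefore $a_{\alpha\beta}\de_{\alpha\beta}z_i=0$ in $B^d_{3/2}$.

\emph{Step 3: the estimates.} By the definition of $\EE$, we have $\sum_i\int|Dz_i|^2\le C(n)$. Hence the first and second derivatives of $z_i$ on $B^d_1$ are bounded independently of $T$. Put $b:=\EE\,Dz_1(0)$, and assume that $\ell/\EE\to L\in[0,\infty]$.

If $L<\infty$, the ordering of the sheets gives $(t_i-t_1)/\EE\to L_i\in[0,L]$ along a subsequence, with $L_Q=L$. The functions $z_i-z_1+L_i$ are nonnegative solutions with average $L_i$ on $B_1^d$. By the Harnack inequality and interior estimates,
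\[
|Dz_i(0)-Dz_1(0)|\le CL,\qquad\lim\frac{\vartheta\ell'}\EE=\avg_{B^d_\vartheta}(z_Q-z_1+L)\ge c_0L ,
\]
where we take $c_0\le1/2$. If $L=\infty$, then $\vartheta\ell'=\ell+O(\EE)\ge\ell/2$ for large $j$. In both cases the second inequality in \eqref{decay} follows. Finally, $\mathcal B$ contributes $o(\EE^2)$ to $(\EE')^2$, so
\[
\limsup\frac{(\EE')^2}{\EE^2}\le\vartheta+C\sum_i\avg_{B^d_{2\vartheta}}|Dz_i-Dz_1(0)|^2\le C\bigl(\vartheta+\min\{1,L\}^2\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sheeting}]
We prove the following statement by induction on $Q$.

\smallskip
\emph{For all $\Lambda,T,\tau$ there is $\eta>0$ such that, if a $(\Lambda,T)$-stack has at most $Q$ sheets, $\EE\le\eta$, and an approximate tangent plane at $0\in\Sigma$, then this plane has slope at most $\tau$.}
\smallskip

The number of sheets is at most $C\Lambda$. So the theorem follows from Corollary~\ref{lip}, once we apply the statement after translating almost any point of $\Sigma$ over $B_1^d$ to the origin and dilating by $2$.

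For $Q=0$ the statement is vacuous, by Lemma~\ref{blowup}(i). Let $V$ have $Q\ge1$ sheets. Choose $\Lambda'\ge(Q+1)2^d\omega_d+\Lambda$ so large that, for $r\le1$ and $|b|\le1$, the image of $V$ under $(y,t)\mapsto r^{-1}(y,t-b\cdot y)$ is a stable limit with constants $\Lambda',r\delta$. Let $C_0,c_0$ correspond to $\Lambda'$, and set $K:=2C_0$. Fix $\vartheta$ such that
\[
C_0\vartheta^{1/2}\le1/4,\qquad c_0/\vartheta\ge4C_0+K^2 ,
\]
and then put $T':=\max\{T,8/\vartheta\}$.

By Lemma~\ref{blowup} and a contradiction argument, every $(\Lambda',T')$-stack with $Q$ sheets and sufficiently small excess admits a vector $b$, with $|b|\le C_0\EE$, for which \eqref{decay} holds. It is also as close as we wish to $Q$ horizontal planes, in the sense of (i). If $\ell\le1$ and $0\in\Sigma$, its support over $B_1^d$ then lies in $\{|t|\le2\}$. In that case $V^{\vartheta,b}$ has $Q$ sheets and satisfies the mass and height conditions of a $(\Lambda',T')$-stack.

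Starting from $V^{(0)}:=V$, we define $V^{(j+1)}:=(V^{(j)})^{\vartheta,b_j}$. We stop at the first index $J\le\infty$ with $\ell_J>1$. The construction is legitimate as long as the excesses $\EE_j$ stay small and $\sum|b_j|\le1$. Both conditions follow inductively, for small $\eta$, from \eqref{summable} below.

By \eqref{decay}, we always have $\EE_{j+1}\le K\EE_j$. If $\ell_j\le\EE_j/(4C_0)$, then $\EE_{j+1}\le\EE_j/2$. If instead $\ell_j>\EE_j/(4C_0)$, then $\ell_{j+1}\ge K^2\ell_j$, so the second alternative holds at the next step as well. Suppose that it first occurs at $j_0$. For $j_0\le j<J$ we get
\[
1\ge\ell_j\ge K^{2(j-j_0)}\frac{\EE_{j_0}}{4C_0},\qquad\EE_{j+1}\le K^{j+1-j_0}\EE_{j_0}.
\]
In particular $J<\infty$ in this case. Summing the geometric series, we obtain in all cases
\begin{equation}\label{summable}
\sum_{j\le J}\EE_j\le C\EE_0^{1/2},\qquad\sum_{j<J}|b_j|\le C\EE_0^{1/2}.
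\end{equation}

If $J=\infty$, then $\EE_j\to0$. The tangent plane at $0$ therefore has slope $\sum_jb_j$, and we are done.

If $J<\infty$, then $V^{(J)}$ is close to $Q$ planes with $\tau_Q-\tau_1>3/4$. Over $B_1^d$, its support misses a horizontal slab of thickness $1/(4Q)$ which separates these planes into two nonempty groups. Cut along the middle of the slab, keep the part containing $0$, and dilate by $8Q$. The result is a stack with fewer than $Q$ sheets and excess at most $C\EE_J$, whose constants depend only on $\Lambda'$, $T'$ and $Q$. For small $\eta$, its slope at $0$ is at most $\tau/2$ by the inductive hypothesis. By \eqref{summable}, the slope of $V$ at $0$ is at most $\tau$.
\end{proof}

\section{Size of the singular set}

For a stable limit and a point $x\in\Sigma$, set
\[
\Theta(x,r):=r^{-d}\|V\|(B_r(x)),\qquad\kappa(x,r)^2:=r^{2-d}\int_{B_r(x)}|A|^2\,dV .
\]
If stable limits converge as in Remark~\ref{compact}, then Theorem~\ref{sheeting} applies to them in a small cylinder around any regular point of the limit. In particular, limits of singular points are singular.

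\begin{lemma}\label{criterion}
A stable limit satisfying \eqref{hutch} with $A=0$ is locally a multiple of a hyperplane. Consequently, a point $x$ of any stable limit is regular if $\Theta(x,r_j)$ is bounded and $\kappa(x,r_j)\to0$ along some sequence $r_j\to0$.
\end{lemma}

\begin{proof}
We work in a ball. Taking $Y=\psi(\nu)\Pi X(x)$ in \eqref{hutch}, we see that $\psi(\nu)V$ is stationary for the area, for every smooth even $\psi\ge0$. Disintegrating with respect to $\nu$, we find that almost every conditional measure is invariant along $\nu^\perp$. Thus $V$ is a superposition of flat discs contained in $\Sigma$.

The set $\Sigma$ has locally finite $\HH^d$ measure, so near each of its points it is a finite union of hyperplanes through that point. After a linear change of variables all of them have slope at most $1$. By Corollary~\ref{lip}, there is only one.

For the second assertion, the rescalings of $V$ by $r_j$ about $x$ subconverge in $B_1$ to a stable limit satisfying \eqref{hutch} with $A=0$. This limit is regular at the origin, so $x$ is regular.
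\end{proof}

\begin{proposition}\label{partial}
Let $V$ be a stable limit. If $d\le2$, then $\Sing V=\emptyset$. If $d\ge3$, then $\dim_\HH\Sing V\le d-2$. If moreover $\Theta$ is bounded, then $\HH^{d-2}(\Sing V)=0$.
\end{proposition}

\begin{proof}
Recall that $|H|\le C|A|$. The isotropic monotonicity identity \cite[\S17]{Sim} and Cauchy--Schwarz give, for $s<r$,
\[
\Theta(x,s)\le C\Theta(x,r)+C\Bigl(\int_0^r\kappa(x,\rho)\frac{d\rho}\rho\Bigr)^2 .
\]
By Lemma~\ref{criterion}, $x$ is regular whenever $\kappa(x,r)=O(r^\beta)$ for some $\beta>0$. If $d=1$, this holds everywhere. If $d\ge3$, it holds outside a set of zero $\HH^{d-2+2\beta}$ measure, because $|A|^2\|V\|$ is a Radon measure. This proves the dimension bound.

If $d=2$, then $\kappa(x,r)\to0$ at every point. Also, Simon's monotonicity formula for $H\in L^2$ \cite[Appendix A]{KS} gives $\Theta(x,s)\le C\Theta(x,r)+C\int_{B_r(x)}|H|^2\,dV$. So every point is regular.

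Finally, the measure $|A|^2\|V\|$ vanishes on sets of finite $\HH^{d-2}$ measure. The standard density theorem \cite[\S3]{Sim} then gives $\kappa(x,r)\to0$ for $\HH^{d-2}$-a.e.\ $x$, and Lemma~\ref{criterion} proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mathcal S$ be the set of points $x$ such that, for every $r>0$, $u_k$ is unstable in $B_r(x)$ for all large $k$. By \eqref{Im}, $\#\mathcal S\le m$. By Theorem~\ref{A}, $V$ is a stable limit near every point outside $\mathcal S$. Proposition~\ref{partial} now gives (i).

\emph{Proof of (ii) for $n\ge4$.} We use the covering argument of \cite{ASS}. We claim that there is $\alpha\in(0,1)$ with the following property. Suppose that $x\in\Sing V$ and that $V$ is a stable limit in a small coordinate ball $B_{2r}(x)$. Then $\Sing V\cap\overline B_r(x)$ is covered by finitely many balls, centered on this set, with radii $r_i\le r/4$ satisfying
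\[
\sum_ir_i^{d-2-\alpha}\le\tfrac12r^{d-2-\alpha}.
\]
Otherwise, rescale counterexamples for $\alpha=1/j$ to $B_2$. They subconverge to a stable limit with bounded density ratios. By Proposition~\ref{partial}, its singular set in $\overline B_1$ is covered by finitely many open balls with $\sum(2s_i)^{d-2}\le1/4$. For large $j$, these balls also cover the singular set in $\overline B_1$ of the $j$-th counterexample. Recentering them and doubling their radii gives a contradiction. Iterating the claim, we get $\HH^{d-2-\alpha}(\Sing V\setminus\mathcal S)=0$.

\emph{Proof of (ii) for $n=3$.} We must remove a point of $\mathcal S\cap\Sigma$, which we take as the origin of a chart. The argument is of the type used in \cite{Whi}. There is $r_0>0$ such that, for every $s\in(0,r_0)$, infinitely many $u_k$ are stable in $B_{r_0}\setminus\overline B_s$. Indeed, otherwise we would find $m+1$ disjoint annuli contradicting \eqref{Im}. So $V$ is a stable limit in these annuli. It is smooth there, and $A$ is its classical second fundamental form, by Lemma~\ref{ordered}.

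Apply \eqref{schoen} with a cutoff at scale $s$, use the density bound, and let $s\to0$. This gives $\int_{B_{r_0/2}}|A|^2\,dV<\infty$. By the density bound again, $V$ has isotropic mean curvature in $L^2$ across the origin, so its tangent varifolds there are cones \cite[Appendix A]{KS}. By Lemma~\ref{criterion}, the link of such a cone is a disjoint union of great circles. Thus each tangent cone is a single plane with multiplicity.

By Theorem~\ref{sheeting}, as $r\to0$ the set $\Sigma\cap(B_{2r}\setminus B_{r/2})$ is a finite union of disjoint graphs of slope $o(1)$ over a plane depending on $r$. The graphs are single-valued because they are ordered. Near the origin, $\Sigma\setminus\{0\}$ is therefore a finite union of punctured discs. Each such disc $S$ meets $\de B_r$ in one closed curve of length at most $Cr$.

Let $\mathcal I(r):=\int_{S\cap B_r}|A|^2$, and let $L(r)$ be the length of the Gauss image of $S\cap\de B_r$. Then $L(r)^2\le Cr\mathcal I'(r)$, so $L(s)\to0$ along a sequence $s\to0$. The integral of $\det A$ over $S\cap(B_r\setminus B_s)$ is the signed area of the Gauss image. Capping off its two boundary curves, we see that it lies within $CL(r)^2+CL(s)^2$ of $4\pi\mathbb Z$. When $r$, $L(r)$ and $L(s)$ are small, the multiple of $4\pi$ must be zero. Since \eqref{minimal} implies $|A|^2\le C-C\det A$, we obtain
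\[
\mathcal I(r)\le Cr\mathcal I'(r)+Cr^2
\]
for small $r$; this is trivial when $L(r)$ is not small. Hence $\mathcal I(r)\le Cr^\beta$ for some $\beta>0$.

By the Poincar\'e inequality, the averages of $\nu$ over dyadic annuli of $S$ converge. The oscillation of $\nu$ on these annuli tends to $0$, so $\nu$ has a limit at the origin. Thus $S\cup\{0\}$ is a $C^1$ graph near $0$. It solves the Euler--Lagrange equation weakly across the origin, and so it is smooth. Two such discs would touch at a single point, against the strong maximum principle. Therefore the origin is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Take the critical points given by Proposition~\ref{minmax}. Their energies lie between two positive constants, so Theorem~\ref{A} applies and $V\ne0$. By Corollary~\ref{minmax2}, they satisfy $(I_1)$, and $\|V\|(B_r(x))\le Cr^{n-1}$ for all $x$ and $r$. The conclusion follows from Theorem~\ref{B}(ii).
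\end{proof}

\end{document}
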